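\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\|#1\|}

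\begin{document}

\title[Automatic continuity for real-analytic diffeomorphisms]{Automatic continuity for groups of real-analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurtado proved that homomorphisms between the groups $\Diff^\infty_0$ of closed manifolds are continuous and, answering a question of Ghys, that they are trivial when they lower the dimension. His proof rests on diffeomorphisms with small support. We prove both statements for the group $\Diff^\omega_0(M)$ of real-analytic diffeomorphisms, which has no such elements, whenever the closed manifold $M$ carries a nontrivial analytic circle action. They hold for all actions by bi-Lipschitz homeomorphisms of compact manifolds. We also show that every action by smooth diffeomorphisms extends to $\Diff^\infty_0(M)$. The main tool is a factorization of the analytic diffeomorphisms close to the identity into commutators with an element of finite order.
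\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A classical theme in the theory of transformation groups is that the multiplication in a large group of transformations remembers the space on which it acts. Whittaker \cite{Whittaker} and Filipkiewicz \cite{Filipkiewicz} showed that isomorphisms between groups of homeomorphisms, or of $C^r$ diffeomorphisms with $r\le\infty$, come from maps between the manifolds. General homomorphisms are harder to understand. In 1991 Ghys \cite{Ghys} proved that the action of $\Diff^\infty_0(S^n)$ does not extend smoothly to the ball, and asked whether a nontrivial homomorphism $\Diff_0^\infty(M)\to\Diff_0^\infty(N)$ forces $\dim M\le \dim N$. After the work of Mann \cite{Mann15} on one-dimensional targets, Hurtado \cite{Hurtado} answered the question by proving that all these homomorphisms are continuous. Groups of homeomorphisms have even stronger continuity properties \cite{Mann16,RS}, and there is now a structure theory for continuous actions \cite{ChenMann}.

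These results use two facts: a transformation close to the identity is a product of transformations with small support, and transformations with disjoint supports commute. For instance, Hurtado relies on a theorem of Militon \cite{Militon}, following \cite{Avila,CF}, that encodes a whole sequence of diffeomorphisms in finitely many by placing its terms in disjoint balls.

None of this is available in the group $\Diff^\omega_0(M)$ of real-analytic diffeomorphisms isotopic to the identity, whose nontrivial elements have full support. Accordingly, much less is known about its algebraic structure (see \cite[\S11]{Navas} for the circle). Herman \cite{Herman} proved that it is simple when $M$ is a torus, and Tsuboi \cite{Tsuboi} proved that it is perfect for several classes of manifolds with a circle action. To our knowledge, the analytic case of the problem of Ghys and Hurtado has remained open, its first half even for $M=N=S^1$:

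\begin{quote}
\emph{Is every action of the abstract group $\Diff^\omega_0(M)$ by diffeomorphisms of a compact manifold $N$ continuous? Must it be trivial if $\dim N<\dim M$?}
\end{quote}

We answer both questions for every $M$ with a circle action. The action may have fixed points and arbitrary isotropy, so the result covers all spheres, tori, projective spaces, compact connected Lie groups and products $M'\times S^1$. It does not cover manifolds without a circle action.

\begin{theorem*}
Let $M$ be a closed connected real-analytic manifold with a nontrivial analytic circle action, and let $N$ be a compact connected smooth manifold, possibly with boundary. Let $\Phi$ be any homomorphism from $\Diff^\omega_0(M)$ to the group of bi-Lipschitz homeomorphisms of $N$.
\begin{enumerate}
\item $\Phi$ is continuous for the uniform topology. If it takes values in $\Diff^r(N)$, with $r\in\{1,2,\dots,\infty\}$, it is continuous for the $C^r$ topology.
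\item If $\dim N<\dim M$, then $\Phi$ is trivial.
\item If $\Phi$ takes values in $\Diff^\infty(N)$, then it extends to a continuous homomorphism $\Diff^\infty_0(M)\to\Diff^\infty(N)$.
\end{enumerate}
\end{theorem*}

The proof has three parts. In Section~\ref{sec:fact} (Theorem~\ref{theo:fact}) we obtain a substitute for fragmentation. If $\tau$ is a rotation of even order, every analytic diffeomorphism close to the identity is a product of fixed conjugates of commutators $[p,\tau]$, where $p$ is small and commutes with $\tau^2$. Since we cannot localize supports, we localize complex singularities. In Section~\ref{sec:cont} (Theorem~\ref{theo:cont}) we apply this factorization twice to the rotations of order $2^n$, first to bound $\Phi$ near the identity and then to prove that it is continuous. In Section~\ref{sec:struct} (Theorems~\ref{theo:dim} and~\ref{theo:ext}) we pass to Lie algebras and deduce (2) and (3). Section~\ref{sec:spheres} classifies the smooth actions in the critical dimension and gives the analytic version of Ghys's theorem on the ball.

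Several known techniques enter the argument. From complex analysis we use Grauert's method of bumps \cite{Grauert}, the idea of exposing a boundary point \cite{DFW}, and Forstneri\v c's way of splitting holomorphic maps on Cartan pairs \cite{For03,For07}. Removing a finite-dimensional obstruction by adjusting parameters is the device of Arnold \cite{Arnold} on which \cite{Herman} is based, although no small divisors appear here. The infinite composition in Section~\ref{sec:cont} is of the kind introduced by Anosov and Katok \cite{AK}. The plan of first proving boundedness and then studying the resulting limits is Hurtado's. The treatment of subalgebras of finite codimension follows Grabowski \cite{Grabowski}.

\section{Notation and elementary results}\label{sec:notation}

Throughout the paper, $M$ and $N$ are as in the theorem above. We denote by $G=\Diff^\omega_0(M)$ the group of analytic diffeomorphisms of $M$ that are smoothly isotopic to the identity, and by $\fg$ the Lie algebra of analytic vector fields. We fix a Riemannian metric on $N$ and write $\Lip(N)$ for the group of bi-Lipschitz homeomorphisms. Group commutators are $[a,b]=aba^{-1}b^{-1}$.

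After dividing by a finite subgroup, the circle $\TT=\RR/\ZZ$ acts effectively, so we regard it as a subgroup of $G$. Let $\tau_n\in\TT$ be the class of $2^{-n}$. Then $\tau_{n+1}^2=\tau_n$.

We may assume that $M$ is an analytic submanifold of $\RR^d$ and that $\TT$ acts by orthogonal maps. Indeed, take an analytic embedding \cite{Grauert} and replace it by a Fej\'er mean of high order with respect to the action. This is still an analytic embedding, and its components lie in a finite-dimensional invariant space of functions.

The nearest point retraction $\pi$ onto $M$ extends to a holomorphic retraction of a neighborhood of $M$ in $\CC^d$ onto a complexification of $M$. It commutes with $\TT$ and with the conjugation $\sigma(z)=\bar z$. On the complexification, the function
\[
\vp(z)=|\im z|^2
\]
is strictly plurisubharmonic, is invariant under $\TT$ and $\sigma$, and has a transversally nondegenerate minimum along $M$. We fix $s_0>0$ so small that the tubes
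\[
M_s=\{\vp<s\},\qquad 0<s\le s_0,
\]
are relatively compact in the complexification and $d\vp\neq0$ on $\{0<\vp\le s_0\}$. These tubes are connected Stein manifolds \cite{Grauert}. We put $X=M_{s_0}$.

A vector field on an open subset of $X$ is viewed as a map $v$ to $\CC^d$ with $v(z)\in T_zX$. The maps $D\pi(z)$ are projections of $\CC^d$ onto $T_zX$ that depend holomorphically on $z$. The images $Y_1,\dots,Y_d$ of the coordinate vectors are therefore holomorphic fields that span $TX$. On $M$, the field $Y_j$ is the gradient of the coordinate $x_j$. We put $\sigma_*v(z)=\overline{v(\bar z)}$ and call $v$ \emph{real} if $\sigma_*v=v$.

Let $D$ be a $\sigma$-invariant open set with $M\subset D\Subset X$. We denote by $E(D)$ the real Banach space of bounded real holomorphic fields on $D$, with the supremum norm. For $D=M_s$ we write $E_s$ and $\norm{\cdot}_s$. The formula
\[
e_v(z)=\pi(z+v(z))
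\]
identifies the small elements of $E(D)$ with the holomorphic maps $D\to X$ that commute with $\sigma$ and are uniformly close to the inclusion. By Cauchy estimates, these maps restrict to elements of $G$. We use this chart without further notice. Thus we write $f\in E(D)$ for a map $f$, and the origin of $E(D)$ is the identity. If $v$ is invariant under an element of $\TT$, then $e_v$ commutes with it.

We say that $f_j\to f$ in $G$ if $\norm{f_jf^{-1}}_s\to0$ for some $s$. This is convergence in the usual topology of $G$ \cite{KM}. That topology is determined by sequences, because $\fg$ is the inductive limit of the spaces $E_s$ and the inclusions between them are compact.

\begin{lemma}\label{lem:elem}
Let $D'\Subset D$ be open sets as above.
\begin{itemize}
\item[(P1)] Near the origin, $(f,h)\mapsto fh$ is a smooth map $E(D)\times E(D')\to E(D')$, and $f\mapsto f^{-1}$ is a smooth map $E(D)\to E(D')$. Their differentials at the origin are $(u,v)\mapsto u+v$ and $u\mapsto-u$.
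\item[(P2)] If $g\in G$ extends biholomorphically to a neighborhood of $\overline D$, with values in $X$ and commuting with $\sigma$, then $f\mapsto gfg^{-1}$ is a local diffeomorphism $E(D)\to E(gD)$ with differential $g_*$.
\item[(P3)] If $t_j\to0^+$ and $f_j/t_j\to v$ in $E_s$, then $f_j^{\lfloor t/t_j\rfloor}\to\exp(tv)$ in $E_{s/2}$ for all small $t>0$.
\item[(P4)] Every smooth isotopy from $\id$ to $f\in G$ is homotopic, with fixed ends, to an analytic isotopy $f_t$. There is $s$ such that $\norm{f_tf_{t'}^{-1}}_s\to0$ uniformly as $|t-t'|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
On the complexified spaces, composition and conjugation are bounded near the origin, and their value at each point $z$ is holomorphic in the arguments. Hence they are holomorphic. The inverse is obtained by solving $fh=\id$ with the implicit function theorem. Property (P3) is the convergence of Euler's method in the complex tube.

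For (P4), approximate the isotopy $[0,1]\times M\to\RR^d$ in the $C^1$ norm by a polynomial map. Correct the two ends by a term affine in $t$, and compose with $\pi$. Applying $\pi$ to the linear interpolation between the two isotopies gives the homotopy. The last claim holds because $f_t$ and $f_t^{-1}$ are jointly analytic on $[0,1]\times M$.
\end{proof}

We use the following classical estimate.

\begin{lemma}[See \cite{HL,Kerzman}]\label{lem:dbar}
Let $\Omega$ be a relatively compact, smoothly bounded, strongly pseudoconvex open set in a Stein manifold. There is a linear operator, bounded for the supremum norms, that assigns to each bounded smooth $\bar\partial$-closed $(0,1)$-form $\alpha$ on $\Omega$ a smooth function $w$ with $\bar\partial w=\alpha$.
\end{lemma}

The last lemma is an identity of the type used in \cite{Grabowski}. It holds for real-analytic and for holomorphic fields.

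\begin{lemma}\label{lem:identity}
Let $\fh$ be a linear space of vector fields, $V$ a field and $x$ a function. If $[V,Z]$ and $[xV,Z]$ belong to $\fh$ for every field $Z$, then $V(x)^2Z\in\fh$ for every field $Z$.
\end{lemma}

\begin{proof}
The field $B(Z)=[V,xZ]-[xV,Z]=V(x)Z+Z(x)V$ belongs to $\fh$ for all $Z$, and $B\big(V(x)Z-\tfrac12Z(x)V\big)=V(x)^2Z$.
\end{proof}

\section{A factorization theorem near the identity}\label{sec:fact}

In this section we prove the result that replaces fragmentation. It is essential for Section~\ref{sec:cont} that the width of the tube on which the factors are controlled does not depend on the order of $\tau$.

\begin{theorem}\label{theo:fact}
Let $\tau\in\TT$ have finite even order, and let $0<s<s_0/4$. There exist $g_1,\dots,g_k\in G$, a ball $\mathcal U$ around the origin of $E_{2s}$, and continuous maps $p_1,\dots,p_k:\mathcal U\to E_{s/2}$ such that $p_i(\id)=\id$, every $p_i(f)$ commutes with $\tau^2$, and
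\begin{equation}\label{eq:fact}
f=\prod_{i=1}^k g_i^{-1}\,[p_i(f),\tau]\,g_i\qquad\text{for all } f\in\mathcal U.
\end{equation}
\end{theorem}

The construction goes as follows. Let $f$ be holomorphic on $M_s$ and let $\zeta\in\partial M_s$. After a small change of coordinates, the images of $\zeta$ under the nontrivial powers of $\tau$ lie outside the closed tube. We can then find a map $p$ that commutes with $\tau^2$ and has the same singularities as $f$ near $\zeta$. The other singularities of $[p,\tau]$ created by the symmetry lie outside the tube. Dividing $f$ by this commutator therefore enlarges its domain near $\zeta$. After finitely many steps the remainder is holomorphic on a wider tube, so it depends compactly on $f$. We then remove it with the help of finitely many parameters.

We fix $\tau$ and $s$ for the rest of the section, and put
\[
\Sigma=\partial M_s,\qquad \widehat\Gamma=\langle\tau,\sigma\rangle,\qquad \Gamma=\langle\tau^2,\sigma\rangle .
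\]
These are finite abelian groups of isometries of $\CC^d$ that preserve $X$ and $\vp$. Since $\tau$ has even order, $\tau\notin\Gamma$. The first lemma provides the change of coordinates.

\begin{lemma}\label{lem:expose}
Let $\zeta\in\Sigma$. There are $g\in E_{2s}$, arbitrarily close to the identity, and $\lambda>0$, arbitrarily close to $1$, such that $\omega=g(\zeta)$ has trivial stabilizer in $\widehat\Gamma$ and
\begin{equation}\label{eq:expose}
d(\vp\circ g)_\zeta=\lambda\, d\vp_\zeta,\qquad
\vp\circ g<\vp(\omega)\quad\text{on }\overline{M_s}\setminus\{\zeta,\bar\zeta\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: an infinitesimal version.} With the complex bilinear product of $\CC^d$, define
\[
F(z)=-2i\,(\im\zeta)\cdot(z-\zeta)-\tfrac12(z-\zeta)\cdot(z-\zeta).
\]
A direct computation gives $\re F=\vp-s-\frac12|z-\zeta|^2$.

Take a holomorphic field $Y$ on $X$ with $\partial\vp(Y)=1$ at $\zeta$. Since $\zeta\ne\bar\zeta$, we can multiply it by a polynomial with prescribed $1$-jets at these two points. In this way we get a field $W$ such that $a=\partial\vp(W)$ satisfies $a(\zeta)=1$ and $d(\re a)_\zeta=0$, and vanishes to second order at $\bar\zeta$. Hence, on $\overline{M_s}$,
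\[
|a(z)|\le1+C|z-\zeta|^2,\qquad |a(z)|\le C|z-\bar\zeta|^2 .
\]
For $L>0$ consider the real field $V=e^{LF}W+\sigma_*(e^{LF}W)$. The function $h=d\vp(V)$ is
\[
h(z)=2\re(ae^{LF})(z)+2\re(ae^{LF})(\bar z),
\]
and $h(\zeta)=2$. Let $\Sigma^+=\{z\in\Sigma:|z-\zeta|\le|z-\bar\zeta|\}$. On this set $|z-\bar\zeta|^2\ge s$. Writing $\varrho=|z-\zeta|$ and fixing $L$ large, we obtain $c>0$ with
\begin{equation}\label{eq:peak}
h(z)\le2(1+C\varrho^2)e^{-L\varrho^2/2}+2C\varrho^2e^{-Ls/2}\le2-c\varrho^2\qquad\text{on }\Sigma^+ .
\end{equation}
In particular $\zeta$ is a critical point of $h|_\Sigma$, so $dh_\zeta=c'\,d\vp_\zeta$ for some real $c'$.

\medskip
\emph{Step 2: correction of the $1$-jet.} Put $g_\ep=e_{\ep V}$ and $\lambda=1+\ep c'$. Then $\vp\circ g_\ep=\vp+\ep h+O(\ep^2)$ in $C^2(\overline{M_s})$. The fixed set of each nontrivial element of $\widehat\Gamma$ is nowhere dense in $X$, so there is a point $\omega$ with trivial stabilizer within distance $\ep^2$ of $g_\ep(\zeta)$. Since $\partial\vp$ does not vanish near $\zeta$, there is a complex linear map $J:T_\zeta X\to T_\omega X$ with
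\[
J=Dg_\ep(\zeta)+O(\ep^2),\qquad \partial\vp_\omega\circ J=\lambda\,\partial\vp_\zeta .
\]

Real polynomials realize every complex $1$-jet at the non-real point $\zeta$. Hence a fixed finite-dimensional space of real holomorphic fields on $X$ realizes every $1$-jet of a holomorphic field at $\zeta$. The $1$-jet of $e_v$ at $\zeta$ is a locally invertible smooth function of that of $v$. So there is a field $U_\ep=O(\ep^2)$ in this space such that $g=e_{\ep V+U_\ep}$ satisfies $g(\zeta)=\omega$ and $Dg(\zeta)=J$. This gives the equality in \eqref{eq:expose}.

The function $\vp\circ g-\vp(\omega)-\ep(h-2)$ on $\Sigma$ has $C^2$ norm $O(\ep^2)$ and zero $1$-jet at $\zeta$. It is therefore $O(\ep^2\varrho^2)$. For small $\ep>0$, \eqref{eq:peak} gives the inequality in \eqref{eq:expose} on $\Sigma^+\setminus\{\zeta\}$. It holds on the rest of $\Sigma\setminus\{\zeta,\bar\zeta\}$ by symmetry, and in $M_s$ because $\vp\circ g$ is strictly plurisubharmonic.
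\end{proof}

For a smooth $\sigma$-invariant real function $\psi$ on $X$ we put
\[
D_\psi=\{\vp-s+\psi<0\}.
\]
We fix $\nu_0>0$ such that, if $\norm{\psi}_{C^2}<\nu_0$, then $D_\psi$ is smoothly bounded and strongly pseudoconvex, and $M_{s/2}\Subset D_\psi\Subset M_{5s/4}$. The next lemma is one step of the construction.

\begin{lemma}\label{lem:step}
For every $\zeta\in\Sigma$ there are $g\in G$, a $\sigma$-invariant neighborhood $U$ of $\zeta$ in $X$, and $\nu\in(0,\nu_0)$ with the following property. Let $\psi'\le\psi$ be smooth $\sigma$-invariant functions that agree outside $U$, and let $t>0$. Assume that $\norm{\psi}_{C^2}+t<\nu$ and $\norm{\psi'}_{C^2}+t<\nu$. Then there is a smooth map
\[
f\in E(D_{\psi-t})\longmapsto(p,f')\in E_{s/2}\times E(D_{\psi'+t}),
\]
defined near the origin and sending it to the origin, such that $p$ commutes with $\tau^2$ and
\[
f=g^{-1}[p,\tau]\,g\,f'\qquad\text{in } G.
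\]
\end{lemma}

\begin{proof}
\emph{Step 1: invariant domains.} Take $g$, $\lambda$ and $\omega$ from Lemma~\ref{lem:expose}, and put $s'=\vp(\omega)$. The domain $gD_\psi$ has the defining function
\[
\rho_\psi=\lambda\,(\vp-s+\psi)\circ g^{-1}\qquad\text{on } M_{3s/2}.
\]
By \eqref{eq:expose}, the function $\delta=\rho_0-(\vp-s')$ has zero $1$-jet at $\omega$. Its $C^2$ norm, and $|s-s'|$, are as small as we wish.

For $r>0$ let $B_j=\{z\in X:|z-\omega|<jr\}$. Let $\chi(z)=\chi_0(|z-\omega|/r)$, where $\chi_0$ is a fixed cutoff with values in $[0,1]$, so that $\chi=1$ on $B_3$ and $\chi$ is supported in $B_4$. Since the $1$-jet of $\delta$ vanishes, $\norm{\chi\delta}_{C^2}\le C\norm{\delta}_{C^2}$ with $C$ independent of small $r$. For $\kappa>0$ define the $\Gamma$-invariant function and domain
\[
\theta_\psi=\vp-s'-\kappa+\sum_{\gamma\in\Gamma}\big(\chi\cdot(\rho_\psi-\vp+s'+\kappa)\big)\circ\gamma^{-1},
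\qquad A_\psi=\{\theta_\psi<0\}.
\]
Note that $\rho_\psi-\vp+s'+\kappa=\delta+\kappa+\lambda\,\psi\circ g^{-1}$.

We choose the data in the following order.
\begin{itemize}
\item We take $g$ and $\lambda$ such that $|s-s'|+C\norm{\delta}_{C^2}<\nu_0/2$.
\item We take $r$ such that the closed balls $\gamma\overline{B_4}$, $\gamma\in\widehat\Gamma$, are disjoint and lie in $M_{3s/2}$, and only those with $\gamma\in\{1,\sigma\}$ meet $g\overline{M_s}$. This is possible because, by \eqref{eq:expose}, $g\overline{M_s}$ meets $\{\vp\ge s'\}$ only at $\omega$ and $\bar\omega$.
\item We take $\kappa$, and then $\nu$, so small that the following holds whenever $\norm{\psi}_{C^2}<\nu$. First, $\norm{\theta_\psi-(\vp-s)}_{C^2}<\nu_0$. Second,
\begin{equation}\label{eq:position}
gD_\psi\subset\{\vp<s'+\kappa\},\qquad gD_\psi\cap\gamma B_4=\emptyset\quad\text{for }\gamma\in\widehat\Gamma\setminus\{1,\sigma\}.
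\end{equation}
\end{itemize}

Let $U=g^{-1}(B_1\cup\sigma B_1)$. Given $\psi$ and $\psi'$ as in the statement, we write
\[
D=gD_\psi,\qquad D'=gD_{\psi'},\qquad A=A_\psi,\qquad A'=A_{\psi'} .
\]
The sets $A\subset A'$ are $\Gamma$-invariant, smoothly bounded and strongly pseudoconvex. They contain $M_{s/2}$ and agree outside $\Gamma B_1$. The sets $D\subset D'$ agree outside $B_1\cup\sigma B_1$. We claim that
\begin{equation}\label{eq:domains}
A\cap B_3=D\cap B_3,\qquad D\subset A,\qquad D'\subset A',\qquad D'\subset\tau A .
\end{equation}
The equality holds because $\theta_\psi=\rho_\psi$ on $B_3$. On $B_4$ the function $\theta_\psi$ is a convex combination of $\rho_\psi$ and $\vp-s'-\kappa$, and both are negative on $D$. Outside $\Gamma B_4$ it equals $\vp-s'-\kappa$. Together with \eqref{eq:position} and the symmetry $\sigma$, this gives $D\subset A$, and in the same way $D'\subset A'$. Finally, since $\tau\notin\Gamma$, \eqref{eq:position} shows that $\tau^{-1}D'$ misses $\Gamma B_4$ and lies in $\{\vp<s'+\kappa\}$. Hence $\tau^{-1}D'\subset A$.

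\medskip
\emph{Step 2: the linear equation.} Let $E^\Gamma(A)\subset E(A)$ be the subspace of $\tau^2$-invariant fields. We show that the map
\begin{equation}\label{eq:linear}
E^\Gamma(A)\times E(D')\longrightarrow E(D),\qquad(a,b)\longmapsto(a-b)|_D,
\end{equation}
has a bounded linear right inverse.

Let $\chi_1$ be a cutoff equal to $1$ on $B_2$ and supported in $B_3$. For $u\in E(D)$, the field
\[
\tilde u=\sum_{\gamma\in\Gamma}\gamma_*(\chi_1u)
\]
is well defined, smooth and $\Gamma$-invariant on $A$, by \eqref{eq:domains}. The form $\bar\partial\tilde u$ is bounded by a constant times $\norm{u}$ and vanishes on $A\cap\Gamma B_2$. It therefore extends by zero to a smooth $\bar\partial$-closed form on $A'$.

We apply Lemma~\ref{lem:dbar} on $A'$ to its $d$ components, project the solution to $TX$ with $D\pi$, and average over $\Gamma$. The result is a bounded $\Gamma$-invariant field $w$ on $A'$ such that $\tilde u-w$ is holomorphic on $A$ and $w$ is holomorphic on $A'\cap\Gamma B_2$. Put $a=\tilde u-w\in E^\Gamma(A)$, and $b=a-u$ on $D$. On $D\cap(B_2\cup\sigma B_2)$ we have $\tilde u=u$, so $b=-w$ there. This formula extends $b$ to an element of $E(D')$. Both $a$ and $b$ are bounded linear functions of $u$.

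\medskip
\emph{Step 3: the nonlinear equation.} Let $\hat f=gfg^{-1}\in E(gD_{\psi-t})$. Since $D\Subset gD_{\psi-t}$, property (P1) shows that
\[
(\hat f,p,q)\longmapsto p|_D-\hat f\circ q|_D\in E(D),\qquad (p,q)\in E^\Gamma(A)\times E(D'),
\]
is smooth near the origin. Its differential there with respect to $(p,q)$ is \eqref{eq:linear}. The implicit function theorem gives $p$ and $q$, depending smoothly on $f$ and vanishing at the origin, with $p=\hat fq$. Hence, on $M$,
\[
\hat f=pq^{-1}=[p,\tau]\,(\tau p\tau^{-1})\,q^{-1}.
\]
The map $\tau p\tau^{-1}$ is defined on $\tau A\supset D'$, and $gD_{\psi'+t}\Subset D'$. By (P1) and (P2), the map $f'=g^{-1}(\tau p\tau^{-1})q^{-1}g$ belongs to $E(D_{\psi'+t})$ and depends smoothly on $f$. It remains to restrict $p$ to $M_{s/2}$.
\end{proof}

The following lemma ensures that we have enough parameters to remove the remainder.

\begin{lemma}\label{lem:ideal}
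Let $v_0\neq0$ be a real holomorphic field on $X$, and let $0<s_1<s_0$. In the Lie algebra of all real holomorphic fields on $M_{s_1}$, the ideal generated by $v_0$ is the whole algebra.
\end{lemma}

\begin{proof}
Let $\fa$ be the complexification of this ideal. The holomorphic functions $h$ on $M_{s_1}$ such that $hZ\in\fa$ for all holomorphic fields $Z$ form an ideal $I$ of the ring of holomorphic functions. We must show that $1\in I$.

If $v\in\fa$ and $u$ is a function, then $v(u)v=[v,uv]\in\fa$. Lemma~\ref{lem:identity}, with $V=v$ and $x=v(u)$, gives $v(v(u))^2\in I$.

Let $z\in\overline{M_{s_1}}$. The field $v_0$ vanishes to finite order at $z$, and a bracket with a suitable $Y_j$ lowers a positive order by one. So some $v\in\fa$, holomorphic on $X$, has $v(z)\ne0$. Take an affine function $l$ with $l(z)=0$ and $v(l)(z)\neq0$. For $u=l^2$, the function $v(v(u))$ does not vanish at $z$. By compactness, $I$ contains finitely many functions without a common zero. Since $M_{s_1}$ is Stein, they generate the unit ideal by Cartan's Theorem~B.
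\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fact}]
\emph{Enlarging the tube.} Cover $\Sigma$ by neighborhoods $U_1,\dots,U_m$ from Lemma~\ref{lem:step}. Choose smooth $\sigma$-invariant functions $\beta_j\ge0$, compactly supported in $U_j$, with $\sum_j\beta_j>2m$ on $\Sigma$. For small $t>0$ put
\[
\psi_j=t\,(2j-\beta_1-\dots-\beta_j),\qquad 0\le j\le m .
\]
We apply Lemma~\ref{lem:step} for $j=1,\dots,m$, with $\psi=\psi_{j-1}+t$ and $\psi'=\psi-t\beta_j$. The $j$-th step passes from $D_{\psi_{j-1}}$ to $D_{\psi_j}$. We have $D_{\psi_0}=M_s$. Since $\psi_m<0$ on a neighborhood of $\Sigma$ independent of $t$, the last domain $D_{\psi_m}$ contains $\overline{M_s}$ for small $t$. It thus contains $M_{s_1}$ for some $s_1\in(s,2s)$. For all small $f\in E_s$ we obtain
\begin{equation}\label{eq:PR}
f=P(f)\,R(f),
\end{equation}
where $P(f)$ is a product of the form \eqref{eq:fact}, and $R$ is a smooth map to $E_{s_1}$ with $R(\id)=\id$. The operator $K=DR(\id)$ maps $E_s$ to $E_{s_1}$. By Montel's theorem it is compact as an operator on $E_s$. Hence $I-K$ is Fredholm.

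\medskip
\emph{Choice of the parameters.} Fix $s<s_3<s_2<s_1$. Take $x\in M$ with a free orbit under $\langle\tau\rangle$, and a real holomorphic field on $X$ that is nonzero at $x$ and zero on the rest of this orbit. Its average $a$ over $\langle\tau^2\rangle$ satisfies $v_0:=a-\tau_*a\ne0$. For small $g\in E_{s_2}$, the curve
\[
\mu\longmapsto g^{-1}[e_{\mu a},\tau]\,g
\]
is smooth in $E_{s_3}$, and its velocity at $\mu=0$ is $(g^{-1})_*v_0$.

We claim that these velocities span $E_s$ modulo the range of $I-K$. Since this range is closed and of finite codimension, it suffices to show that a continuous functional $\xi$ on $E_s$ that vanishes on the range and on the velocities is zero. Take $g=\exp(t_1Z_1)\cdots\exp(t_jZ_j)$, where the $Z_i$ are real holomorphic fields on $M_{s_1}$. Differentiating $\xi((g^{-1})_*v_0)=0$ once in each $t_i$ at the origin, we see that $\xi$ vanishes on all iterated brackets of $v_0$ with such fields. By Lemma~\ref{lem:ideal} it vanishes on $E_{s_1}$. Then $\xi=\xi\circ K=0$, as claimed.

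We can thus choose $h_1,\dots,h_l\in G$ such that the map
\[
c(\mu)=\prod_{i=1}^l h_i^{-1}[e_{\mu_ia},\tau]\,h_i\in E_{s_3},\qquad\mu\in\RR^l\text{ small},
\]
satisfies $Dc(0)\RR^l+(I-K)E_s=E_s$.

\medskip
\emph{Removal of the remainder.} For small $f\in E_{2s}$ we consider the equation
\begin{equation}\label{eq:fixed}
R\big(c(\mu)^{-1}f\,w\big)-w=0\qquad\text{in } E_s,
\end{equation}
with unknowns $(\mu,w)\in\RR^l\times E_s$. The left-hand side is smooth by (P1). Its differential at the origin with respect to the unknowns is
\[
(\mu,w)\longmapsto-K\,Dc(0)\mu-(I-K)w .
\]
This map is onto, because $Kv\equiv v$ modulo the range of $I-K$, and its kernel has finite dimension. So \eqref{eq:fixed} has a solution $(\mu,w)$ that depends smoothly on $f$ and vanishes at the origin. Applying \eqref{eq:PR} to $c(\mu)^{-1}fw$ and cancelling $w$, we get
\[
f=c(\mu)\,P\big(c(\mu)^{-1}fw\big),
\]
which has the form \eqref{eq:fact}.
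\end{proof}

\begin{remark}\label{rem:generate}
Each factor in \eqref{eq:fact} is the product of a conjugate of $\tau$ and a conjugate of $\tau^{-1}$. By (P4), it follows that $G$ is generated by the conjugates of the involution $\tau_1$. In particular, $G$ is generated by flows of analytic vector fields.
\end{remark}

\section{An automatic continuity theorem}\label{sec:cont}

We now prove the first part of the theorem stated in the introduction.

\begin{theorem}\label{theo:cont}
Every homomorphism $\Phi:G\to\Lip(N)$ is continuous as a map to $\Homeo(N)$. If $\Phi(G)\subset\Diff^r(N)$, with $r\in\{1,2,\dots,\infty\}$, then it is continuous as a map to $\Diff^r(N)$.
\end{theorem}

The proof uses the Lipschitz case of the Hilbert--Smith conjecture, due to Repov\v s and \v S\v cepin \cite{RepovsScepin}: a compact group that acts continuously and effectively by Lipschitz homeomorphisms on a connected Riemannian manifold is a Lie group. The compact group will be provided by the next result, which is a local form of Bergman's property \cite{Bergman}.

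\begin{proposition}\label{prop:bounded}
Let $W_1\subset W_2\subset\cdots$ be symmetric subsets of $G$ that contain the identity and whose union is $G$. For every $t\in(0,s_0)$ there is $m$ such that every $f\in E_t$ with $\norm{f}_t<1/m$ is a product of $m$ elements of $W_m$.
\end{proposition}

\begin{proof}
We may decrease $t$, so we assume that $t=2s$ with $s<s_0/4$. We claim that there are $n$ and $m$ such that
\begin{equation}\label{eq:claim}
[p,\tau_{n+1}]\in W_m^6\quad\text{whenever }\norm{p}_{s/2}<1/m\text{ and } p\tau_n=\tau_np .
\end{equation}

Suppose not. We construct $p_1,p_2,\dots$ inductively, writing $H_0=\id$ and $H_n=p_1\cdots p_n$. Given $H_{n-1}$, take a large $m_n\ge n$ such that $W_{m_n}$ contains $H_{n-1}$ and $\tau_{n+1}$. Then take $p_n$ commuting with $\tau_n$ such that
\[
\norm{p_n}_{s/2}<1/m_n,\qquad[p_n,\tau_{n+1}]\notin W_{m_n}^6 .
\]
Fix widths $s/2>t_1>t_2>\dots>s/4$. If each $m_n$ is large enough, (P1) shows that $H_n$ is a small element of $E_{t_n}$ and that $H_n$ converges in $E_{s/4}$ to a small element $h$. In particular $h\in G$.

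For $j>n$ the map $p_j$ commutes with $\tau_{n+1}$, which is a power of $\tau_j$. So $H_n^{-1}h$ commutes with $\tau_{n+1}$, and therefore
\[
[p_n,\tau_{n+1}]=H_{n-1}^{-1}\,h\,\tau_{n+1}\,h^{-1}H_{n-1}\,\tau_{n+1}^{-1}.
\]
For large $n$ we have $h\in W_{m_n}$, so the right-hand side belongs to $W_{m_n}^6$. This contradiction proves \eqref{eq:claim}.

Now apply Theorem~\ref{theo:fact} with $\tau=\tau_{n+1}$, and enlarge $m$ so that $W_m$ contains $g_1,\dots,g_k$. For small $f\in E_{2s}$ all the maps $p_i(f)$ satisfy the conditions in \eqref{eq:claim}. Hence $f\in W_m^{8k}$, and we enlarge $m$ once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cont}]
Let $f_j\to\id$ in $E_{2s}$, where we may assume that $s<s_0/4$. We have to show that $\Phi(f_j)\to\id$.

\medskip
\emph{A compact group of limits.} Let $W_m$ be the set of $f\in G$ such that $\Phi(f)$ and its inverse are $m$-Lipschitz. By Proposition~\ref{prop:bounded} there is $C$ such that $\Phi(f)$ is $C$-bi-Lipschitz for all $f$ near the origin of $E_{s/4}$. The $C$-bi-Lipschitz homeomorphisms form a compact subset of $\Homeo(N)$.

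Consider the set of all limits in $\Homeo(N)$ of sequences $\Phi(h_j)$, where $h_j\to\id$ in $E_t$ for some $t>s/4$. By (P1) this set is a group, and it consists of $C$-bi-Lipschitz maps. Its closure $\cK$ is a compact group of bi-Lipschitz homeomorphisms. It acts effectively on the interior of $N$, so it is a compact Lie group.

Let $\cK_n$ be the closed subgroup of elements of $\cK$ that commute with $\Phi(\tau_n)$. Since $\tau_n=\tau_{n+1}^2$, we have $\cK_{n+1}\subset\cK_n$. A decreasing sequence of closed subgroups of a compact Lie group is eventually constant. We fix $n$ such that
\begin{equation}\label{eq:stable}
\cK_n=\cK_{n+1}.
\end{equation}

\medskip
\emph{Uniform convergence.} We factor $f_j$ as in \eqref{eq:fact}, with $\tau=\tau_{n+1}$. For each $i$, the maps $p_i(f_j)$ commute with $\tau_n$ and tend to the identity in $E_{s/2}$. Hence every subsequence has a further subsequence along which each $\Phi(p_i(f_j))$ converges to some $\gamma_i\in\cK_n$. By \eqref{eq:stable}, $\gamma_i$ commutes with $\Phi(\tau_{n+1})$. Along this subsequence,
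\[
\Phi(f_j)\longrightarrow\prod_{i=1}^k\Phi(g_i)^{-1}\,[\gamma_i,\Phi(\tau_{n+1})]\,\Phi(g_i)=\id .
\]
Thus the whole sequence converges uniformly to the identity.

\medskip
\emph{Convergence of derivatives.} Assume that $\Phi(G)\subset\Diff^r(N)$, and let $\mathcal V$ be a small ball around the origin of $E_s$. We have just proved that $\Phi:\mathcal V\to\Homeo(N)$ is continuous. The inclusion $\Diff^r(N)\to\Homeo(N)$ is a continuous injection between Polish spaces, so it maps open sets to Borel sets by the Lusin--Souslin theorem. Hence $\Phi:\mathcal V\to\Diff^r(N)$ is Borel. As the target is second countable, its restriction to some comeager set $\mathcal V'\subset\mathcal V$ is continuous.

By (P1) and the inverse function theorem, for large $j$ the map $w\mapsto f_jw$ sends a fixed smaller ball homeomorphically onto an open subset of $\mathcal V$. By Baire's theorem there is $w\in\mathcal V'$ with $f_jw\in\mathcal V'$ for all large $j$. Since $f_jw\to w$, we get $\Phi(f_j)\Phi(w)\to\Phi(w)$ in $\Diff^r(N)$.
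\end{proof}

\section{On the structure of the actions}\label{sec:struct}

In this section we deduce the two remaining parts of the theorem.

\begin{theorem}\label{theo:dim}
If $\dim N<\dim M$, every homomorphism $\Phi:G\to\Lip(N)$ is trivial.
\end{theorem}

\begin{theorem}\label{theo:ext}
Every homomorphism $\Phi:G\to\Diff^\infty(N)$ is the restriction of a unique continuous homomorphism $\Diff^\infty_0(M)\to\Diff^\infty(N)$.
\end{theorem}

\subsection{Subalgebras of finite codimension}

For $x\in M$, let $\fg_x$ be the subalgebra of fields that vanish at $x$. Its codimension is $\dim M$. The first part of the next lemma is due to Grabowski \cite{Grabowski}. We include a proof because we need the uniformity in the second part.

\begin{lemma}\label{lem:codim}
For every $m$ there are an integer $k$, a constant $C$ and a finite-dimensional normed space $\cP\subset\fg$ such that the following holds for every subalgebra $\fh\subset\fg$ of codimension at most $m$.
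\begin{enumerate}
\item If $\fh\ne\fg$, then $\fh\subset\fg_x$ for some $x\in M$.
\item For every $v\in\fg$ there is $v'\in\cP$ with $v-v'\in\fh$ and $\norm{v'}\le C\norm{v}_{C^k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $I=\{a\in C^\omega(M):a\fg\subset\fh\}$ is an ideal of $C^\omega(M)$. The kernel $\fh_1$ of the representation of $\fh$ on $\fg/\fh$ has codimension at most $m_1=m+m^2$ in $\fg$, and $[\fh_1,\fg]\subset\fh$.

Fix a coordinate $x_i$. By counting linear conditions, there is a real polynomial $Q\ne0$ of degree at most $2dm_1$ such that $Q(x_i)Y_j$ and $x_jQ(x_i)Y_j$ belong to $\fh_1$ for all $j$. Lemma~\ref{lem:identity}, with $V=Q(x_i)Y_j$ and $x=x_j$, gives $Q(x_i)^2|Y_j|^4\in I$. Since $\sum_j|Y_j|^4>0$, we get $Q(x_i)^2\in I$.

Assume that $M\subset[-R,R]^d$. We discard the irreducible factors of $Q^2$ that have no root in $[-R,R]$, which give units, and multiply by a power of the variable. In this way we find monic polynomials $q_1,\dots,q_d$ of degree $l=4dm_1+1$, with all their roots in $[-R,R]$, such that $q_i(x_i)\in I$.

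\medskip
(1) If $\fh\neq\fg$, then $I$ is proper. Its elements have a common zero $x$, since otherwise a finite sum of their squares would be a unit. The formula $[v,aZ]=v(a)Z+a[v,Z]$ shows that $v(I)\subset I$ for $v\in\fh$. So all derivatives of $q_i(x_i)$ along $v$ vanish at $x$. By analyticity, the orbit of $x$ under $v$ stays in the finite set $\{q_1(x_1)=\dots=q_d(x_d)=0\}$. Hence $v(x)=0$.

\medskip
(2) We have $v=\sum_jv_jY_j$, where $v_j$ are the components of $v$ in $\RR^d$. Using $\pi$ and a cutoff, extend $v_j$ to a smooth function on $\RR^d$ whose $C^k$ norm, for $k=dl$, is at most a constant times $\norm{v}_{C^k}$. Apply Hermite interpolation at the roots of $q_i$ in each variable $x_i$ successively. This gives a polynomial $r_j$ of degree less than $l$ in each variable. Its coefficients in the Newton basis are divided differences, so they are bounded by a constant times $\norm{v}_{C^k}$, uniformly in the roots.

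On $M$, the analytic function $v_j-r_j$ is a combination of the $q_i(x_i)$ with smooth coefficients. At every point it is therefore such a combination with formal coefficients and, by Krull's theorem, with convergent ones. By Cartan's Theorem~B for real-analytic manifolds \cite{Cartan}, it is a combination with coefficients in $C^\omega(M)$. Thus $v_j-r_j\in I$. We take $v'=\sum_jr_jY_j$, and let $\cP$ be the space of all fields of this form.
\end{proof}

\subsection{The dimension bound}

\begin{proof}[Proof of Theorem~\ref{theo:dim}]
Let $y\in N$, let $G_y$ be its stabilizer, and put
\[
\fh=\{v\in\fg:\exp(tv)\in G_y\text{ for all } t\}.
\]
By Theorem~\ref{theo:cont}, $G_y$ is closed. Hence (P3) gives the implication
\begin{equation}\label{eq:tangent}
f_j\in G_y,\quad t_j\to0^+,\quad f_j/t_j\to v\text{ in some } E_s\quad\Longrightarrow\quad v\in\fh .
\end{equation}
Applying it to $\exp(tu)\exp(tv)$ and to $[\exp(\sqrt t\,u),\exp(\sqrt t\,v)]$, we see that $\fh$ is a subalgebra.

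We claim that its codimension is at most $\dim N$. Otherwise there is a space $F\subset\fg$ of dimension $\dim N+1$ with $F\cap\fh=0$. The map $v\mapsto\Phi(e_v)y$ is continuous near the origin of $F$. By invariance of domain it is not injective on any neighborhood of the origin. So there are $v_j\ne w_j$ in $F$, tending to $0$, with $f_j=e_{w_j}^{-1}e_{v_j}\in G_y$. Put $t_j=|v_j-w_j|$. By (P1), $f_j=v_j-w_j+o(t_j)$ in a fixed space $E_s$. Along a subsequence, $f_j/t_j$ converges to a unit vector of $F$, which contradicts \eqref{eq:tangent}.

If $\dim N<\dim M$, Lemma~\ref{lem:codim}(1) now gives $\fh=\fg$. So every flow fixes every point of $N$, and $\Phi$ is trivial by Remark~\ref{rem:generate}.
\end{proof}

\subsection{Extension to smooth diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{theo:ext}]
Uniqueness holds because $G$ is dense in $\Diff^\infty_0(M)$.

\medskip
\emph{Step 1: the Lie algebra.} For $v\in\fg$, the one-parameter group $\Phi(\exp tv)$ is continuous in $\Diff^\infty(N)$ by Theorem~\ref{theo:cont}. By the Bochner--Montgomery theorem \cite[Chapter~V]{MZ}, it is the flow of a smooth field $\Phi_*v$, which is tangent to $\partial N$. By (P3), the flows of $u+v$ and of $[u,v]$ are limits in $G$ of the usual products of the flows of $u$ and $v$. The same product formulas hold on $N$. Hence $\Phi_*$ is a homomorphism of Lie algebras.

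Fix an integer $r\ge0$. For $y\in N$, the fields $v$ such that $\Phi_*v$ has zero $r$-jet at $y$ form a subalgebra, whose codimension is bounded independently of $y$. By Lemma~\ref{lem:codim}(2), the $r$-jet of $\Phi_*v$ at $y$ equals that of $\Phi_*v'$ for some $v'\in\cP$ with $\norm{v'}\le C\norm{v}_{C^k}$. Since $\cP$ has finite dimension and does not depend on $y$, we obtain
\[
\norm{\Phi_*v}_{C^r}\le C_r\norm{v}_{C^{k(r)}}\qquad\text{for all } v\in\fg .
\]
By density, $\Phi_*$ extends to a continuous homomorphism on the Lie algebra of smooth vector fields of $M$.

\medskip
\emph{Step 2: integration.} We follow the standard argument of \cite[\S8]{Milnor}. Let $\widetilde G$ be the universal cover of $\Diff_0^\infty(M)$. To a smooth isotopy starting at the identity, with generating field $a_t$, we associate the time-one map of $\Phi_*a_t$. For a smooth family $f_{t,u}$ with generating fields $a$ and $b$, the fields $\partial_t+a$ and $\partial_u+b$ commute on $[0,1]^2\times M$. So $\partial_t+\Phi_*a$ and $\partial_u+\Phi_*b$ commute on $[0,1]^2\times N$. Hence the time-one map depends only on the homotopy class of the isotopy with fixed ends. The product of $\widetilde G$ is represented by concatenating generating fields, so we obtain a homomorphism $\Psi:\widetilde G\to\Diff^\infty(N)$. Using the isotopies $e_{tv}$, with $v$ small and smooth, we see that $\Psi$ is continuous.

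\medskip
\emph{Step 3: comparison with $\Phi$.} Let $H\subset\widetilde G$ be the subgroup of the elements $\tilde f$ that project to some $f\in G$ and satisfy $\Psi(\tilde f)=\Phi(f)$. By construction, $H$ contains the lifts of all analytic flows.

Write $\tau_1=\exp Z$, where $Z$ is a multiple of the generator of $\TT$. In \eqref{eq:fact}, with $\tau=\tau_1$, each factor is
\[
g^{-1}[p,\tau_1]\,g=\exp\big((g^{-1}p)_*Z\big)\,\exp\big(-(g^{-1})_*Z\big).
\]
Lifting each exponential along its flow, we obtain a lift of $f\in\mathcal U$ that belongs to $H$. This lift depends continuously on $f$ and is trivial for $f=\id$. Hence $H$ contains the class of every path in $\mathcal U$ that starts at the identity. By (P4) and subdivision, $H$ is the whole preimage of $G$ in $\widetilde G$. In particular, $\Psi$ is trivial on the kernel of the covering. It therefore descends to $\Diff^\infty_0(M)$, where it extends $\Phi$.
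\end{proof}

\section{Application to the critical dimension and to spheres}\label{sec:spheres}

We first describe the smooth actions in the smallest possible dimension. For the group $\Diff_0^\infty(M)$ this was done in \cite{Hurtado}.

\begin{corollary}\label{cor:equal}
Assume that $N$ is closed and that $\dim N=\dim M$. For every nontrivial homomorphism $\Phi:G\to\Diff^\infty(N)$ there is a smooth covering $\varpi:N\to M$ such that $\varpi\circ\Phi(f)=f\circ\varpi$ for all $f\in G$.
\end{corollary}

\begin{proof}
For $y\in N$, the subalgebra $\fh_y=\{v:\Phi_*v(y)=0\}$ has codimension at most $\dim M$. By Lemma~\ref{lem:codim}(1), it equals $\fg$ or some $\fg_x$.

Suppose that $\fh_y=\fg$. The linear parts at $y$ define a representation of $\fg$, whose kernel is an ideal of finite codimension. If this ideal were proper, it would lie in some $\fg_x$. It would then be zero, because brackets lower the order of vanishing, and this is impossible since $\fg$ has infinite dimension. So the representation is trivial. The map $\Phi(\tau_1)$ then has finite order, fixes $y$, and has the identity as derivative at $y$. Hence it is the identity, and $\Phi$ is trivial by Remark~\ref{rem:generate}.

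Thus $\fh_y=\fg_{\varpi(y)}$ for a unique point $\varpi(y)$. The map $\varpi$ is equivariant because $\fh_{\Phi(f)y}=f_*\fh_y$. Let $F$ be a complement of $\fh_y$. The maps $v\mapsto\exp(\Phi_*v)y$ and $v\mapsto\exp(v)\varpi(y)$ are local diffeomorphisms at the origin of $F$, and $\varpi$ carries the first to the second. So $\varpi$ is a local diffeomorphism between closed connected manifolds, hence a covering.
\end{proof}

We now take $M=S^n$. Its group of analytic diffeomorphisms contains $\mathrm{SL}_{n+1}(\ZZ)$, so \cite{BFH} already excludes faithful $C^2$ actions on closed manifolds of smaller dimension when $n\ge2$. Our results give the following.

\begin{corollary}\label{cor:sphere}
Let $n\ge1$ and $G=\Diff^\omega_0(S^n)$.
\begin{enumerate}
\item Every action of $G$ by bi-Lipschitz homeomorphisms of a compact connected manifold of dimension less than $n$ is trivial.
\item Every nontrivial action of $G$ by smooth diffeomorphisms of a closed connected $n$-manifold is smoothly conjugate to the standard one.
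\item The standard action does not extend to an action by smooth diffeomorphisms of the closed ball $B^{n+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (1) is Theorem~\ref{theo:dim}. For (2), the covering in Corollary~\ref{cor:equal} is trivial if $n\geq 2$. If $n=1$, an orbit of $\Phi(\TT)$ is a loop in $N$ that projects to a generator of $\pi_1(S^1)$, so the covering is again trivial.

For (3), such an action would extend to $\Diff^\infty_0(S^n)$ by Theorem~\ref{theo:ext}. By density, the extension would still be standard on the boundary. Ghys \cite{Ghys} proved that no homomorphism $\Diff_0^\infty(S^n)\to\Diff^\infty_0(B^{n+1})$ has this property.
\end{proof}

Some differentiability is needed in (3), since coning extends the standard action to the ball by bi-Lipschitz homeomorphisms.

\section{Final remarks}

We close with some comments on the scope of the results.

\bigskip
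\emph{Manifolds without a circle action.} The circle provides a chain of elements of finite order $\tau_n=\tau_{n+1}^2$ that all preserve the same complex tubes. Proposition~\ref{prop:bounded} needs the whole chain. We do not know whether that proposition, or Theorems~\ref{theo:cont}, \ref{theo:dim} and~\ref{theo:ext}, hold for every closed manifold, for example for a surface of genus two.

\bigskip
\emph{Finite-dimensional subgroups.} Theorem~\ref{theo:cont} fails for the Lie subgroups of $G$. For instance, a discontinuous field automorphism of $\CC$ gives a discontinuous action of the M\"obius group $\mathrm{PSL}_2(\CC)$ by analytic diffeomorphisms of $S^2$. The theorem shows that such an action never extends to $\Diff_0^\omega(S^2)$.

\bigskip
\emph{Other targets.} Proposition~\ref{prop:bounded} does not involve $N$. It shows, for example, that every representation of $G$ by bounded operators on a Banach space is uniformly bounded near the origin of each $E_s$. Our argument does not treat actions by arbitrary homeomorphisms, because their moduli of continuity do not admit a countable exhaustion. Nor does it treat homomorphisms to general separable groups, which is the setting of \cite[Question~5.8]{Mann16} for differentiable diffeomorphisms.

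\end{document}
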